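\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\into}{\int_{\Omega}}
\newcommand{\dx}{\,\mathrm{d}x}
\DeclareMathOperator{\dist}{dist}

\title[On accumulating eigenvalues of the $p$-Laplacian]{On accumulating eigenvalues of the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenvalue problem
\begin{equation*}
	-\operatorname{div}\left(|\nabla u|^{p-2}\nabla u\right)=\lambda|u|^{p-2}u \quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
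\end{equation*}
on a bounded domain $\Omega\subseteq\R^N$. For $p\neq2$ and $N\geq2$ it is an old question whether the eigenvalues form a discrete set, even if $\Omega$ is a ball. We answer it in the negative: for every $N\geq3$ and every $1<p<2$, the spectrum of the ball has infinitely many finite accumulation points. More generally, eigenvalues accumulate on every bounded domain which has a dihedral symmetry of sufficiently high order and meets the axis of symmetry. This includes the cube for $1<p\leq1.59$. On Lipschitz domains the same results hold for the Neumann problem. In the last part we drop the symmetry and show that all domains sufficiently close to a ball have arbitrarily many Dirichlet eigenvalues outside the Ljusternik-Schnirelmann sequence. The proofs rest on an eigenfunction with infinitely many independent directions of descent, the quantitative deformation lemma and the Borsuk-Ulam theorem.
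\end{abstract}

\maketitle

\section{Introduction}

The basic problem of nonlinear spectral theory is to describe the critical values of the Rayleigh quotient
\begin{align}\label{Eq:Rayleigh}
	R(v)=\frac{\into|\nabla v|^p\dx}{\into|v|^p\dx},\qquad v\in W^{1,p}_0(\Omega)\setminus\{0\},
\end{align}
where $\Omega\subseteq\R^N$ is a bounded domain and $1<p<\infty$. These are the numbers $\lambda$ for which
\begin{align}\label{Eq:Problem}
	-\Delta_pu:=-\operatorname{div}\left(|\nabla u|^{p-2}\nabla u\right)=\lambda|u|^{p-2}u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega
\end{align}
has a nontrivial weak solution. They are called eigenvalues, and they form a closed set $\Sigma$, the spectrum.

The bottom of the spectrum is well understood. The first eigenvalue is simple and isolated by the works of Anane \cite{Anane} and Lindqvist \cite{Lindqvist-1990}, and the second one was characterized by Anane--Tsouli \cite{Anane-Tsouli}. Ljusternik-Schnirelmann theory provides sequences of eigenvalues which tend to infinity, see Garc\'ia Azorero--Peral \cite{GarciaAzorero-Peral}, Dr\'abek--Robinson \cite{Drabek-Robinson} and Perera \cite{Perera}, and L\^e \cite{Le} for other boundary conditions. Their members are known as variational eigenvalues. On an interval, and for radial functions on a ball, the eigenvalues form a single sequence tending to infinity, see del Pino--Man\'asevich \cite{delPino-Manasevich}. For recent progress on the nodal sets of higher eigenfunctions we refer to Bobkov \cite{Bobkov-Pleijel} and Mercuri \cite{Mercuri}.

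For $p\neq2$ and $N\geq2$, however, it has remained open whether $\Sigma$ is discrete, even for a ball or a cube, see the survey of Lindqvist \cite{Lindqvist-2008}. The closest earlier results concern the weaker question of whether every eigenvalue is variational. Binding--Rynne \cite{Binding-Rynne} showed that this can fail for periodic and Neumann problems with a potential, see also Dr\'abek--Tak\'a\v{c} \cite{Drabek-Takac}. We are also aware of a recent preprint of Bobkov \cite{Bobkov-NonLS}, which we have not been able to consult, announcing nonvariational eigenvalues of \eqref{Eq:Problem} for $p$ close to $2$ on planar rectangles close to a square. For the different quotient $\|\nabla v\|_2/\|v\|_q$ with $1<q<2$, Brasco--Franzina \cite{Brasco-Franzina} found accumulating critical values on an open set with infinitely many components. Their construction uses that the two exponents differ. We know of no earlier example in which the spectrum of \eqref{Eq:Problem} has a finite accumulation point.

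The purpose of this paper is to show that the ball is such an example. We prove that
\begin{center}
	\emph{for all $N\geq3$ and $1<p<2$, the spectrum of a ball in $\R^N$\\ has infinitely many finite accumulation points,}
\end{center}
see Theorem \ref{Th:Ball}. This follows from a result for domains with finite symmetry. Let $\Omega$ be invariant under the symmetry group of a regular $k$-gon, acting on the first two coordinates, and let $\Omega$ meet the axis $\{x_1=x_2=0\}$. The mirrors cut $\Omega$ into $2k$ congruent sectors, and we denote their first eigenvalue by $\Lambda_k$. If
\begin{align}\label{Eq:Condition}
	\left(1-\frac1k\right)^2>\frac{p^2(p-1)}{2(p^2-2p+2)},
\end{align}
which is true whenever $k\geq2/(2-p)$, then Theorem \ref{Th:Accumulation} gives eigenvalues $c_n$ of $\Omega$ with
\begin{align*}
	c_n<\Lambda_k\quad\text{for all }n\in\N\qquad\text{and}\qquad c_n\to\Lambda_k.
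\end{align*}
In particular, infinitely many eigenvalues are not variational. No regularity of $\partial\Omega$ is needed, and for Lipschitz domains the proof also covers the Neumann problem. Moreover, any finite number of eigenvalues below $\Lambda_k$ can be retained when the symmetry is broken. By Theorem \ref{Th:Stability}, for every $n$, all domains sufficiently close to a ball have at least $n$ nonvariational eigenvalues. Our method does not apply if $p>2$ or $N=2$, and we do not decide whether $\Sigma$ is countable.

The scheme of the proof resembles the construction of sign-changing solutions of logarithmic double phase problems by Arora--Crespo-Blanco--Winkert \cite[Section 6]{Arora-CrespoBlanco-Winkert}. They consider the family $sw^+-tw^-$, along which the energy splits into two fibering maps because the supports are disjoint. Hence the energy is smaller on the boundary of a square of parameters than at its center. The quantitative deformation lemma pushes the family down, and the Poincar\'e-Miranda theorem shows that it still meets a set on which the energy is bounded below. We work on cubes of arbitrary dimension $n$, with the family
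\begin{align*}
	u+t_1\psi_1+\dots+t_n\psi_n.
\end{align*}
Here $u$ is the odd extension of the first eigenfunction of a sector and the $\psi_i$ are bumps with disjoint supports centered on the axis. The Borsuk-Ulam theorem takes over the role of the Poincar\'e-Miranda theorem. The resulting minimax values are of the kind introduced by Clark \cite{Clark} for even functionals.

The new point is that every such bump is a direction of descent, however small its support is. The function $u$ vanishes on the axis to some order $\gamma>k$, while $\nabla u$ vanishes only to the order $\gamma-1$. Consequently, up to arbitrarily small errors in the exponents and after the linear terms have canceled, the perturbation $t\psi_i$ raises the denominator of \eqref{Eq:Rayleigh} by at least $c|t|^{p+2/\gamma}$ and the numerator by at most $C(|t|^{p+2/(\gamma-1)}+t^2)$. The first quantity dominates if $p+2/\gamma<2$, and this is \eqref{Eq:Condition}. For $N\geq3$ the axis has room for any number of bumps. The eigenfunction $u$ itself is well known, see Anoop--Dr\'abek--Sasi \cite{Anoop-Drabek-Sasi} and Bobkov--Dr\'abek \cite{Bobkov-Drabek}. We find its behavior at the axis by a blow-up argument in the spirit of Tolksdorf \cite{Tolksdorf-1983}, using the homogeneous solutions of Krol' \cite{Krol} and Aronsson \cite{Aronsson} and the boundary Harnack principle of Lewis--Nystr\"om \cite{Lewis-Nystrom}.

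The plan is the following. Section \ref{Sec:Preliminaries} introduces the symmetric function spaces and states the known results that we use. In Section \ref{Sec:Sector} we construct $u$ and estimate it near the axis. Section \ref{Sec:Fibering} deals with the fibering maps at $u$, and Section \ref{Sec:Accumulation} contains the accumulation theorems together with some examples. Domains without symmetry are treated in Section \ref{Sec:Stability}.

\section{Symmetric function spaces and preliminaries}\label{Sec:Preliminaries}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $B_\rho(x)$ for an open ball and $B_\rho=B_\rho(0)$. Points of $\R^N$ are written as
\begin{align*}
	x=(y,z)\in\R^2\times\R^{N-2},\qquad y=(r\cos\theta,r\sin\theta),
\end{align*}
and $Z=\{r=0\}$ is called the axis. For an integer $k\geq2$, let $\tau$ be the rotation $\theta\mapsto\theta+2\pi/k$ and let $\sigma$ be the reflection $\theta\mapsto-\theta$. They generate a dihedral group of order $2k$. The sector
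\begin{align*}
	S=\left\{x\in\R^N\colon r>0,\ 0<\theta<\pi/k\right\}
\end{align*}
is convex, its faces lie in the mirrors of $\sigma$ and $\tau\sigma$, and every orbit of the group meets $\overline S$ exactly once. We fix the point $e=(\cos\frac{\pi}{2k},\sin\frac{\pi}{2k},0)\in S$. Our hypotheses read as follows.
\begin{enumerate}[label=\textnormal{(H)},ref=\textnormal{H}]
	\item\label{H}
	$N\geq3$, $1<p<2$ and $k\geq2$ satisfies \eqref{Eq:Condition}. The set $\Omega\subseteq\R^N$ is a bounded domain with $\tau(\Omega)=\sigma(\Omega)=\Omega$ and $\Omega\cap Z\neq\emptyset$. Either $W=W^{1,p}_0(\Omega)$, or $\partial\Omega$ is Lipschitz and $W=W^{1,p}(\Omega)$.
\end{enumerate}
After a translation along $Z$ we may suppose that $0\in\Omega$.

\begin{remark}\label{Re:Condition}
	The right-hand side of \eqref{Eq:Condition} equals $\frac{p^2}{2}\cdot\frac{p-1}{1+(p-1)^2}$. On $(1,2)$ it is increasing and smaller than $p^2/4$. Hence \eqref{Eq:Condition} holds if $1-1/k\geq p/2$, that is, if $k\geq2/(2-p)$.
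\end{remark}

The space $W$ carries the norm $\|v\|=(\|\nabla v\|_p^p+\|v\|_p^p)^{1/p}$ and embeds compactly into $L^p(\Omega)$. The quotient $R$ is of class $C^1$ on $W\setminus\{0\}$ with
\begin{align}\label{Eq:Derivative}
	\langle R'(v),\psi\rangle=\frac{p}{\|v\|_p^p}\into\left(|\nabla v|^{p-2}\nabla v\cdot\nabla\psi-R(v)|v|^{p-2}v\psi\right)\dx.
\end{align}
We denote by $\Sigma$ the set of its critical values. According to the choice of $W$, this is the Dirichlet or the Neumann spectrum. Next we define
\begin{align*}
	X=\{v\in W\colon v\circ\tau=v\},\qquad Tv=-v\circ\sigma,\qquad Y=\{v\in X\colon Tv=v\}.
\end{align*}
The map $T$ is a linear isometric involution of $X$ and $R\circ T=R$. Its fixed space $Y$ consists of the functions which are odd with respect to all $k$ mirrors. We put
\begin{align}\label{Eq:Lambda}
	\Lambda=\Lambda_k=\inf_{v\in Y\setminus\{0\}}R(v).
\end{align}
In the Dirichlet case this is the first eigenvalue of $\Omega\cap S$.

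\begin{lemma}\label{Le:Criticality}
	Let \eqref{H} be satisfied. A critical point of the restriction of $R$ to $X\setminus\{0\}$ or to $Y\setminus\{0\}$ is a critical point of $R$ on $W\setminus\{0\}$.
\end{lemma}

\begin{proof}
	Each of the two spaces is the fixed space of a finite group $G$ of linear isometries of $W$ which preserve $R$. If $v$ is fixed by $G$, then $\langle R'(v),\psi\rangle=\langle R'(v),g\psi\rangle$ for all $g\in G$ and $\psi\in W$. So $\psi$ may be replaced by its average over $G$, which lies in the fixed space.
\end{proof}

We need three standard local estimates. For (i) and (ii) see Trudinger \cite{Trudinger} and Mal\'y--Ziemer \cite[Chapter 3]{Maly-Ziemer}, and for (iii) see DiBenedetto \cite{DiBenedetto} and Tolksdorf \cite{Tolksdorf-1984}.

\begin{proposition}\label{Prop:Regularity}
	Let $L\geq1$, $0\leq\mu\leq L$, $0<\rho\leq L$ and let $w$ be a weak solution of $-\Delta_pw=\mu|w|^{p-2}w$ in $B_{2\rho}(x_0)$. Then $w$ is of class $C^1$ and the following hold with constants depending only on $N$, $p$, $L$ and the indicated parameters:
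	\begin{enumerate}[label=\textnormal{(\roman*)}]
		\item if $w\geq0$, then $\sup_{B_\rho(x_0)}w\leq C\inf_{B_\rho(x_0)}w$;
		\item $\sup_{B_\rho(x_0)}|w|^q\leq C_q\,\rho^{-N}\int_{B_{2\rho}(x_0)}|w|^q\dx$ for every $q>0$;
		\item $\|w\|_{C^{1,\vartheta}(B_\rho(x_0))}\leq C_\rho\sup_{B_{2\rho}(x_0)}|w|$ for some $\vartheta\in(0,1)$.
	\end{enumerate}
\end{proposition}

The following form of the boundary Harnack principle is due to Lewis--Nystr\"om \cite{Lewis-Nystrom}.

\begin{theorem}\label{Th:BoundaryHarnack}
	Let $D\subseteq\R^N$ be a bounded Lipschitz domain with $0\in\partial D$. There exist $\rho>0$, $C\geq1$ and $\vartheta\in(0,1)$, depending only on $p$ and $D$, with the following property. If $v_1,v_2$ are positive and $p$-harmonic in $D\cap B_\rho$, continuous on $\overline D\cap B_\rho$ and zero on $\partial D\cap B_\rho$, then
	\begin{align*}
		\left|\log\frac{v_1(x)}{v_2(x)}-\log\frac{v_1(x')}{v_2(x')}\right|\leq C|x-x'|^\vartheta\quad\text{for all }x,x'\in D\cap B_{\rho/C}.
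	\end{align*}
\end{theorem}

We close this section with our two topological tools. The first one is the equivariant quantitative deformation lemma from the book of Willem \cite[Lemmas 2.3 and 3.1]{Willem}, and the second one goes back to Borsuk \cite{Borsuk}.

\begin{lemma}[Quantitative deformation lemma]\label{Le:Deformation}
	Let $X$ be a Banach space with a linear isometric involution $T$, and let $\Phi\in C^1(X)$ and $\emptyset\neq M\subseteq X$ be $T$-invariant. Let $c\in\R$ and $\eps,\delta>0$ be such that $\|\Phi'(v)\|_*\geq8\eps/\delta$ whenever $|\Phi(v)-c|\leq2\eps$ and $\dist(v,M)\leq2\delta$. Then there exists $\eta\in C([0,1]\times X;X)$ such that
	\begin{enumerate}[label=\textnormal{(\roman*)}]
		\item $\eta(0,v)=v$, $\eta(t,Tv)=T\eta(t,v)$ and $\|\eta(t,v)-v\|\leq\delta$ for all $t$ and $v$;
		\item $\Phi(\eta(\cdot,v))$ is nonincreasing for all $v$;
		\item $\Phi(\eta(1,v))\leq c-\eps$ if $v\in M$ and $\Phi(v)\leq c+\eps$.
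	\end{enumerate}
\end{lemma}

\begin{theorem}[Borsuk-Ulam theorem]\label{Th:Borsuk}
	Let $P_n=[-1,1]^n$ and $\ell<n$. Every continuous odd map $\partial P_n\to\R^\ell$ has a zero.
\end{theorem}

\section{Constant sign solutions in a sector}\label{Sec:Sector}

In this section we construct the eigenfunction belonging to $\Lambda$ and determine its order of vanishing on the axis. The model is the homogeneous $p$-harmonic function of Krol' \cite{Krol} and Aronsson \cite{Aronsson}. Since its exponent matters to us, we recall the computation.

\begin{lemma}\label{Le:Model}
	Let \eqref{H} be satisfied. There exist $\gamma>2/(2-p)$ and $h\in C^\infty([0,\pi/k])$ such that $U(x)=r^\gamma h(\theta)$ is positive and $p$-harmonic in $S$, $U=0$ on $\partial S$, $U(e)=1$ and $\nabla U\neq0$ on $\overline S\setminus Z$.
\end{lemma}

\begin{proof}
	For $\gamma\geq1$ let $\nu=\nu(\gamma)>0$ be given by $\nu^2=\gamma\big(\gamma+\frac{2-p}{p-1}\big)$. The function
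	\begin{align*}
		\gamma\mapsto\frac{(\gamma-1)^2}{\nu^2}=\frac{\gamma-1}{\gamma}\cdot\frac{\gamma-1}{\gamma+\frac{2-p}{p-1}}
	\end{align*}
	increases strictly from $0$ to $1$ on $[1,\infty)$, and its value at $2/(2-p)$ is the right-hand side of \eqref{Eq:Condition}. So there is $\gamma>2/(2-p)$ with $(\gamma-1)/\nu=1-1/k$.

	As long as $(h,h')\neq(0,0)$, the equation $\Delta_p(r^\gamma h(\theta))=0$ is equivalent to
	\begin{align*}
		\left(\gamma^2h^2+(p-1)h'^2\right)h''+(p-2)\gamma^2hh'^2+(p-1)\nu^2\left(\gamma^2h^2+h'^2\right)h=0.
	\end{align*}
	This has the form $h''=F(h,h')$ with $F$ smooth and homogeneous of degree one on $\R^2\setminus\{0\}$. By Gronwall's inequality, the solution with $h(0)=0$ and $h'(0)=1$ exists on $\R$ and $(h,h')$ never vanishes. Let $(0,\theta_0)$ be the maximal interval on which $h>0$. There $\xi=h'/h$ satisfies
	\begin{align*}
		-\frac1{\xi'}=\frac{\xi^2+\gamma^2/(p-1)}{(\xi^2+\gamma^2)(\xi^2+\nu^2)}=\frac{\gamma}{\xi^2+\gamma^2}-\frac{\gamma-1}{\xi^2+\nu^2}.
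	\end{align*}
	The right-hand side is positive and its integral over $\xi\in\R$ equals $\pi-\pi(\gamma-1)/\nu=\pi/k$. Hence $\theta_0$ is finite. It follows that $\xi$ decreases from $+\infty$ to $-\infty$, and so $\theta_0=\pi/k$. It remains to multiply $h$ by a positive constant.
\end{proof}

\begin{lemma}\label{Le:Liouville}
	Let \eqref{H} be satisfied and let $w\in C(\overline S)$ be nonnegative and $p$-harmonic in $S$ with $w=0$ on $\partial S$ and $w(e)=1$. Then $w=U$.
\end{lemma}

\begin{proof}
	By Proposition \ref{Prop:Regularity} (i) we have $w>0$ in $S$. We apply Theorem \ref{Th:BoundaryHarnack} in the convex domain $S\cap B_1$ to the functions $w(L\,\cdot)$ and $U(L\,\cdot)$ at the points $x/L$ and $e/L$. For fixed $x\in S$ and large $L$ this gives $|\log(w(x)/U(x))|\leq C(|x-e|/L)^\vartheta$. Now let $L\to\infty$.
\end{proof}

\begin{proposition}\label{Prop:Eigenfunction}
	Let \eqref{H} be satisfied. Then $\Lambda$ is an eigenvalue with an eigenfunction $u\in Y\cap C^1(\Omega)$ such that $u>0$ in $\Omega\cap S$.
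\end{proposition}

\begin{proof}
	By the compact embedding, the infimum in \eqref{Eq:Lambda} is attained at some $v$. Averaging over the group, we can approximate $v$ by smooth functions $v_j\in Y$, with compact support in the Dirichlet case. They vanish on the mirrors, so $\operatorname{sign}(\sin k\theta)|v_j|$ belongs to $Y$ and has the same norms as $v_j$. Passing to the weak limit, we see that $u=\operatorname{sign}(\sin k\theta)|v|$ is a minimizer as well. By Lemma \ref{Le:Criticality} and Proposition \ref{Prop:Regularity}, it is an eigenfunction of class $C^1$. It is nonnegative and nontrivial in $\Omega\cap S$, so its positivity follows from Proposition \ref{Prop:Regularity} (i) once we know that $\Omega\cap S$ is connected.

	The map sending $x$ to the point of its orbit in $\overline S$ is continuous, hence the image $\Omega\cap\overline S$ of $\Omega$ is connected. Every point of this set is the center of a ball $B\subseteq\Omega$, and $B\cap S$ is nonempty and convex. So the point lies in the closure of exactly one component of $\Omega\cap S$, and this component is locally constant on $\Omega\cap\overline S$. Therefore there is only one component.
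\end{proof}

From now on $u$ denotes this eigenfunction. The essential feature of the next result is the strict inequality $\alpha<\beta$.

\begin{proposition}\label{Prop:Axis}
	Let \eqref{H} be satisfied. There exist $\rho_0,C>0$ and exponents $0<\alpha<\beta$ with $\beta>2/(2-p)$ such that $B_{\rho_0}\subseteq\Omega$ and
	\begin{align}\label{Eq:Axis}
		|u(x)|\leq Cr^\beta\quad\text{and}\quad|\nabla u(x)|\geq C^{-1}r^\alpha\quad\text{for all }x\in B_{\rho_0}.
	\end{align}
\end{proposition}

\begin{proof}
	Fix $\rho_1>0$ with $B_{3\rho_1}\subseteq\Omega$. For $\zeta\in Z\cap\overline{B_{\rho_1}}$ and $0<\rho\leq\rho_1$ we set
	\begin{align*}
		m(\zeta,\rho)=u(\zeta+\rho e)>0\qquad\text{and}\qquad u_{\zeta,\rho}(x)=\frac{u(\zeta+\rho x)}{m(\zeta,\rho)}\quad\text{for }x\in B_{2\rho_1/\rho}.
	\end{align*}
	The function $w=u_{\zeta,\rho}$ solves $-\Delta_pw=\Lambda\rho^p|w|^{p-2}w$. It is odd with respect to the mirrors and positive in $S$, and $w(e)=1$.

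	{\bf Claim:} As $\rho\to0$, we have $u_{\zeta,\rho}\to U$ in $C^1$ on compact subsets of $\overline S$, uniformly in $\zeta$.

	We first derive a local bound by the usual Harnack chain argument. Fix $L\geq1$ and let $\rho$ be so small that $w=u_{\zeta,\rho}$ is defined on $B_{4L}$ and $\Lambda\rho^p\leq1$. The constants in this step depend only on $N,p,k,L$. Let $d(x)=\dist(x,\partial S)$. For $x\in S\cap B_{2L}$ we have $B_{d(x)}(x)\subseteq S\cap B_{4L}$, so Proposition \ref{Prop:Regularity} (i) applies on $B_{d(x)/2}(x)$. Since $d$ is concave on $S$,
	\begin{align*}
		d((1-t)x+te)\geq(1-t)d(x)+td(e)\geq c\,(d(x)+t)\quad\text{for }t\in[0,1].
	\end{align*}
	Thus the segment from $x$ to $e$ is covered by a chain of such balls along which $d(x)+t$ grows geometrically. The chain has at most $C(1+\log(1+1/d(x)))$ members. Consequently there is $\kappa\geq1$ with
	\begin{align*}
		w(x)\leq C\left(1+\frac1{d(x)}\right)^\kappa\quad\text{for all }x\in S\cap B_{2L}.
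	\end{align*}
	As $d^{-1/2}$ is integrable on $S\cap B_{2L}$, the symmetry of $|w|$ gives $\int_{B_{2L}}|w|^{1/(2\kappa)}\dx\leq C$. By Proposition \ref{Prop:Regularity} (ii) we obtain $|w|\leq C$ on $B_L$.

	Now take any sequences $\rho_j\to0$ and $\zeta_j\in Z\cap\overline{B_{\rho_1}}$. Since $L$ was arbitrary, Proposition \ref{Prop:Regularity} (iii) shows that a subsequence of $u_{\zeta_j,\rho_j}$ converges in $C^1_{\mathrm{loc}}(\R^N)$. The limit is $p$-harmonic, nonnegative in $S$, zero on $\partial S$ and equal to $1$ at $e$. By Lemma \ref{Le:Liouville} it coincides with $U$ on $\overline S$, which proves the Claim.

	Choose $0<\eps<1/2$ such that $\beta=\gamma-\eps>2/(2-p)$ and put $\alpha=\gamma-1+\eps$. Then $0<\alpha<\beta$. Because $U(e/2)=2^{-\gamma}$ and $\nabla U\neq0$ on the compact arc $A=\{(y,0)\in\overline S\colon|y|=1\}$, the Claim provides $\rho_0\in(0,\rho_1]$ such that, for all $\zeta$ and all $\rho\leq\rho_0$,
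	\begin{gather}
		2^{-\gamma-\eps}\leq u_{\zeta,\rho}(e/2)=\frac{m(\zeta,\rho/2)}{m(\zeta,\rho)}\leq2^{-\gamma+\eps},\label{Eq:Ratio}\\
		|u_{\zeta,\rho}|\leq C\quad\text{and}\quad|\nabla u_{\zeta,\rho}|\geq C^{-1}\quad\text{on }A.\label{Eq:Arc}
	\end{gather}
	The function $m$ is continuous and positive on the compact set where $\rho_0/2\leq\rho\leq\rho_0$. Iterating \eqref{Eq:Ratio}, we get
	\begin{align}\label{Eq:Growth}
		C^{-1}\rho^{\gamma+\eps}\leq m(\zeta,\rho)\leq C\rho^{\gamma-\eps}\quad\text{for }0<\rho\leq\rho_0.
	\end{align}
	Finally, let $x=(y,z)\in\overline S\cap B_{\rho_0}$ with $r>0$. With $\zeta=(0,z)$ and $\omega=(y/r,0)\in A$ we have
	\begin{align*}
		u(x)=m(\zeta,r)\,u_{\zeta,r}(\omega)\qquad\text{and}\qquad\nabla u(x)=\frac{m(\zeta,r)}{r}\,\nabla u_{\zeta,r}(\omega).
	\end{align*}
	So \eqref{Eq:Arc} and \eqref{Eq:Growth} give \eqref{Eq:Axis} at $x$. The other points off the axis are covered by symmetry, and on the axis \eqref{Eq:Axis} only says that $u=0$.
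\end{proof}

\section{Energy functional and fibering maps}\label{Sec:Fibering}

We now consider the energy functional $\ph\colon W\to\R$ given by
\begin{align*}
	\ph(v)=\into\left(|\nabla v|^p-\Lambda|v|^p\right)\dx.
\end{align*}
Note that $\ph(v)<0$ if and only if $v\neq0$ and $R(v)<\Lambda$. Since $u$ is not constant, $\Lambda>0$. For two vectors or two real numbers $a,b$, let
\begin{align*}
	\mathcal B(a,b)=|a+b|^p-|a|^p-p|a|^{p-2}a\cdot b.
\end{align*}
From $\ph(u)=0$ and $\ph'(u)=0$ we obtain
\begin{align}\label{Eq:Expansion}
	\ph(u+\psi)=\into\mathcal B(\nabla u,\nabla\psi)\dx-\Lambda\into\mathcal B(u,\psi)\dx\quad\text{for all }\psi\in W.
\end{align}

\begin{lemma}\label{Le:Remainder}
	Let $1<p\leq s\leq2$. Then $\mathcal B\geq0$ and there exist $C,\delta_0>0$ such that
	\begin{enumerate}[label=\textnormal{(\roman*)}]
		\item $\mathcal B(a,b)\leq C|a|^{p-s}|b|^s$ whenever $a\neq0$;
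		\item $\mathcal B(a,b)\geq\frac12|b|^p$ whenever $|a|\leq\delta_0|b|$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	The sign follows from convexity. If $|b|\leq|a|/2$, Taylor's formula gives $\mathcal B(a,b)\leq C|a|^{p-2}|b|^2$. If $|b|>|a|/2$, then $\mathcal B(a,b)\leq C|b|^p$. In either case (i) follows because $p\leq s\leq2$. For (ii) we may assume by homogeneity that $|b|=1$, and then $\mathcal B(a,b)\to1$ as $a\to0$, uniformly in $b$.
\end{proof}

\begin{proposition}\label{Prop:Fibering}
	Let \eqref{H} be satisfied and let $\psi\in C_0^\infty(B_{\rho_0})$ be not identically zero on $Z$. Then there exists $t_\psi>0$ such that $\ph(u+t\psi)<0$ for $0<|t|\leq t_\psi$.
\end{proposition}

\begin{proof}
	Let $\alpha,\beta$ be as in Proposition \ref{Prop:Axis}. Since $\beta>2/(2-p)$ and $\beta>\alpha$, we can choose $s$ with
	\begin{align*}
		p+\frac2\beta<s<\min\left\{2,\ p+\frac2\alpha\right\}.
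	\end{align*}
	The axis has codimension two and $\alpha(s-p)<2$. Hence Lemma \ref{Le:Remainder} (i) and \eqref{Eq:Axis} yield
	\begin{align}\label{Eq:Cost}
		\into\mathcal B(\nabla u,t\nabla\psi)\dx\leq C|t|^s\,\|\nabla\psi\|_\infty^s\int_{B_{\rho_0}}r^{-\alpha(s-p)}\dx\leq C_1|t|^s.
	\end{align}

	On the other hand, there are $z_0\in\R^{N-2}$ and $\delta>0$ such that $|\psi|\geq\delta$ on the cylinder $\{r<\delta,\ |z-z_0|<\delta\}$. By \eqref{Eq:Axis} we can fix $c>0$ so small that, for all small $t\neq0$, the set
	\begin{align*}
		\Omega_t=\left\{r<c|t|^{1/\beta},\ |z-z_0|<\delta\right\}
	\end{align*}
	lies in this cylinder and $|u|\leq\delta_0\delta|t|\leq\delta_0|t\psi|$ on $\Omega_t$. From $\mathcal B\geq0$ and Lemma \ref{Le:Remainder} (ii) we get
	\begin{align}\label{Eq:Gain}
		\into\mathcal B(u,t\psi)\dx\geq\frac12\delta^p|t|^p|\Omega_t|=C_2|t|^{p+2/\beta}
	\end{align}
	with $C_2>0$. Inserting \eqref{Eq:Cost} and \eqref{Eq:Gain} into \eqref{Eq:Expansion}, we arrive at
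	\begin{align*}
		\ph(u+t\psi)\leq C_1|t|^s-\Lambda C_2|t|^{p+2/\beta},
	\end{align*}
	which is negative for small $t\neq0$.
\end{proof}

Next we combine several fibering maps. For $n\in\N$ let
\begin{align*}
	\Gamma_n=\left\{g\in C(\partial P_n;X\setminus\{0\})\colon g(-t)=Tg(t)\text{ for all }t\in\partial P_n\right\}.
\end{align*}
The following proposition is the reason for the assumption $N\geq3$.

\begin{proposition}\label{Prop:Cube}
	Let \eqref{H} be satisfied. For every $n\in\N$ there exists $g\in\Gamma_n$ with $\max_{\partial P_n}R\circ g<\Lambda$.
\end{proposition}

\begin{proof}
	As $\dim Z\geq1$, the ball $B_{\rho_0}$ contains $n$ disjoint balls with centers $\zeta_1,\dots,\zeta_n\in Z$. Let $\psi_i$ be a smooth function of $|x-\zeta_i|$ with compact support in the $i$-th ball and $\psi_i=1$ near $\zeta_i$. Then $\psi_i\in X$ and $T\psi_i=-\psi_i$. With $t_*=\min_it_{\psi_i}$ we define
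	\begin{align*}
		g(t)=u+t_*\sum_{i=1}^nt_i\psi_i\quad\text{for }t\in\partial P_n.
	\end{align*}
	Since $Tu=u$, we have $Tg(t)=g(-t)$. The supports of the $\psi_i$ are disjoint and $\mathcal B(a,0)=0$, so \eqref{Eq:Expansion} gives
	\begin{align*}
		\ph(g(t))=\sum_{i=1}^n\ph(u+t_*t_i\psi_i).
	\end{align*}
	By Proposition \ref{Prop:Fibering}, all terms are nonpositive and at least one is negative. Thus $g(t)\neq0$ and $R(g(t))<\Lambda$ on the compact set $\partial P_n$.
\end{proof}

\section{Accumulating eigenvalues}\label{Sec:Accumulation}

Our eigenvalues will be the minimax values
\begin{align}\label{Eq:Minimax}
	c_n=\inf_{g\in\Gamma_n}\max_{t\in\partial P_n}R(g(t)),\qquad n\in\N.
\end{align}
They differ from the variational eigenvalues in that the involution $v\mapsto-v$ has been replaced by $T$, which has the nontrivial fixed space $Y$. We begin with the deformation.

\begin{proposition}\label{Prop:Deformation}
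	Let \eqref{H} be satisfied and let $c\in\R\setminus\Sigma$. There exist $\eps>0$ and a continuous map $\hat\eta\colon[0,1]\times(X\setminus\{0\})\to X\setminus\{0\}$ such that $\hat\eta(0,v)=v$, $\hat\eta(t,Tv)=T\hat\eta(t,v)$, $R(\hat\eta(\cdot,v))$ is nonincreasing, and $R(\hat\eta(1,v))\leq c-\eps$ whenever $R(v)\leq c+\eps$.

	The same is true for the Dirichlet problem on an arbitrary bounded domain, with $W^{1,p}_0$ in place of $X$ and the identity in place of $T$.
\end{proposition}

\begin{proof}
	We claim that there is $\eps>0$ such that $\|R'(v)\|_{X^*}\geq32\eps$ for all $v\in X$ with $1/2\leq\|v\|_p\leq3/2$ and $|R(v)-c|\leq2\eps$. Otherwise we find $v_j\in X$ with $1/2\leq\|v_j\|_p\leq3/2$, $R(v_j)\to c$ and $R'(v_j)\to0$ in $X^*$. Along a subsequence, $v_j$ converges to some $v\neq0$, weakly in $X$ and strongly in $L^p(\Omega)$. By Young's inequality and \eqref{Eq:Derivative},
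	\begin{align*}
		\frac1p\left(\|\nabla v_j\|_p^p-\|\nabla v\|_p^p\right)\leq\into|\nabla v_j|^{p-2}\nabla v_j\cdot\nabla(v_j-v)\dx\to0.
	\end{align*}
	The uniform convexity of $L^p$ implies $v_j\to v$ in $X$. So $R(v)=c$ and $R'(v)=0$ on $X$, and Lemma \ref{Le:Criticality} gives the contradiction $c\in\Sigma$.

	Let $\chi\in C^1(\R)$ vanish near $0$ and be equal to $1$ on $[3^{-p},\infty)$. Then $\Phi(v)=\chi(\|v\|_p^p)R(v)$, with $\Phi(0)=0$, belongs to $C^1(X)$ and agrees with $R$ where $\|v\|_p\geq1/3$. By the claim, Lemma \ref{Le:Deformation} applies with $M=\{v\in X\colon\|v\|_p=1\}$ and $\delta=1/4$. For $v\in M$ we have $\|\eta(t,v)\|_p\geq3/4$. Hence $\hat\eta(t,v)=\|v\|_p\,\eta(t,v/\|v\|_p)$ has the required properties. The last assertion is proved in the same way, without Lemma \ref{Le:Criticality}.
\end{proof}

The next lemma supplies the set which the deformed families have to meet.

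\begin{lemma}\label{Le:Detection}
	Let \eqref{H} be satisfied and let $\lambda<\Lambda$. There exist $\ell\in\N$ and a bounded linear map $D\colon X\to\R^\ell$ such that $D\circ T=-D$ and $R(v)>\lambda$ for all $v\in\ker D\setminus\{0\}$.
\end{lemma}

\begin{proof}
	Let $\{f_i\}_{i\in\N}$ be dense in $L^{p/(p-1)}(\Omega)$ and define
	\begin{align*}
		D_\ell v=\left(\into(v-Tv)f_i\dx\right)_{i=1,\dots,\ell}.
	\end{align*}
	Clearly $D_\ell\circ T=-D_\ell$. If no $D_\ell$ has the second property, there are $v_\ell\in\ker D_\ell$ with $\|v_\ell\|_p=1$ and $R(v_\ell)\leq\lambda$. A subsequence converges weakly in $X$ and strongly in $L^p(\Omega)$ to some $v$ with $\|v\|_p=1$, $R(v)\leq\lambda$ and $v=Tv$. This contradicts \eqref{Eq:Lambda}.
\end{proof}

We are ready for our main results.

\begin{theorem}\label{Th:Accumulation}
	Let \eqref{H} be satisfied. Then the numbers $c_n$ in \eqref{Eq:Minimax} are eigenvalues, $c_n<\Lambda_k$ for all $n\in\N$, and $c_n\to\Lambda_k$ as $n\to\infty$. In particular, the spectrum $\Sigma$ is not discrete.
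\end{theorem}

\begin{proof}
	Proposition \ref{Prop:Cube} gives $0\leq c_n<\Lambda$. Suppose that $c_n\notin\Sigma$ and take $\eps$ and $\hat\eta$ from Proposition \ref{Prop:Deformation} with $c=c_n$. There is $g\in\Gamma_n$ with $\max R\circ g\leq c_n+\eps$. Then $\hat\eta(1,g(\cdot))$ belongs to $\Gamma_n$ and $R\leq c_n-\eps$ on its image, which contradicts \eqref{Eq:Minimax}. Hence $c_n\in\Sigma$.

	Now let $\lambda<\Lambda$ and let $\ell$ and $D$ be as in Lemma \ref{Le:Detection}. For $n>\ell$ and $g\in\Gamma_n$, the map $D\circ g\colon\partial P_n\to\R^\ell$ is continuous and odd. By Theorem \ref{Th:Borsuk} it has a zero $t_0$, and there $R(g(t_0))>\lambda$. Thus $\lambda\leq c_n<\Lambda$ for all $n>\ell$.
\end{proof}

\begin{theorem}\label{Th:Ball}
	Let $N\geq3$, $1<p<2$ and let $\Omega\subseteq\R^N$ be a ball or, more generally, a bounded domain which meets $Z$ and is invariant under all rotations about $Z$. Then the accumulation points of the Dirichlet spectrum form an unbounded subset of $\R$. If $\partial\Omega$ is Lipschitz, the same holds for the Neumann spectrum.
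\end{theorem}

\begin{proof}
	By Remark \ref{Re:Condition} and Theorem \ref{Th:Accumulation}, $\Lambda_k$ is an accumulation point for every $k\geq2/(2-p)$. Suppose that the numbers $\Lambda_k$ are bounded. Then minimizers $u_k$ of \eqref{Eq:Lambda} with $\|u_k\|_p=1$ converge in $L^p(\Omega)$, along a subsequence, to some $v\neq0$. As $u_k$ is odd and $2\pi/k$-periodic in $\theta$, the limit $v$ is both odd in $\theta$ and independent of $\theta$. This is impossible.
\end{proof}

A sequence tending to infinity has only finitely many terms below $\Lambda_k$. So, under \eqref{H}, every interval $(\Lambda_k-\eps,\Lambda_k)$ contains infinitely many eigenvalues which belong to none of the sequences from \cite{Drabek-Robinson,GarciaAzorero-Peral,Perera}.

\begin{example}
	Let $N\geq3$. The Dirichlet and the Neumann spectrum both fail to be discrete in the following cases, where we use the monotonicity from Remark \ref{Re:Condition}.
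	\begin{enumerate}[label=\textnormal{(\roman*)}]
		\item $\Omega$ is a ball, a spherical shell or a circular cylinder, and $1<p<2$.
		\item $\Omega$ is a cube and $1<p\leq1.59$. Here $k=4$, and the right-hand side of \eqref{Eq:Condition} is at most $0.554<9/16$.
		\item $\Omega$ is any rectangular box or ellipsoid and $1<p\leq1.3$. Here $k=2$, and the right-hand side of \eqref{Eq:Condition} is at most $0.233<1/4$.
	\end{enumerate}
\end{example}

\section{Domains without symmetry}\label{Sec:Stability}

We finally show that nonvariational eigenvalues do not depend on symmetry. It is classical that critical values at which the homology of the sublevel sets changes are stable. We detect such changes with the cohomological index of Fadell--Rabinowitz \cite{Fadell-Rabinowitz} and transfer them to the whole space by Smith theory, see Bredon \cite[Chapter III]{Bredon}.

Throughout this section $N\geq3$, $1<p<2$, $\Omega=B_1$, $W=W^{1,p}_0(B_1)$ and $k=2^j\geq2/(2-p)$, so that \eqref{H} is satisfied. Homology and cohomology are singular with coefficients in $\Z_2$. For $0\leq i\leq j$, let $W_i\subseteq W$ consist of the functions which are invariant under the rotation by the angle $2\pi/2^i$ about $Z$. Thus $W_0=W$ and $W_j=X$. We put
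\begin{align*}
	E_i^a=\{v\in W_i\setminus\{0\}\colon R(v)<a\},
\end{align*}
and we call an open interval $I\subseteq(0,\Lambda)$ \emph{$i$-trivial} if $H_*(E_i^b,E_i^a)=0$ for all $a<b$ in $I$.

\begin{lemma}\label{Le:Trivial}
	Let $I\subseteq(0,\Lambda)$ be an open interval. Suppose that for arbitrarily small $\eps>0$ there is a domain $\Omega'$ with $B_{1-\eps}\subseteq\Omega'\subseteq B_1$ which has no Dirichlet eigenvalue in $I$. Then $I$ is $0$-trivial.
\end{lemma}

\begin{proof}
	Let $a<b$ be in $I$ and take a relative cycle of $(E_0^b,E_0^a)$. The dilation $v\mapsto v(\cdot/s)$ multiplies $R$ by $s^{-p}$. The cycle and its boundary have compact supports. So, if $\eps$ is small, the dilations with $1-\eps\leq s\leq1$ move the cycle within the pair to one which lies in $W^{1,p}_0(\Omega')\subseteq W$. Since $\Omega'$ has no eigenvalue in the compact interval $[a,b]$, finitely many of the deformations from the last part of Proposition \ref{Prop:Deformation} move this cycle into $E_0^a$ without increasing $R$. Hence its class is zero.
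\end{proof}

Let us recall the Smith sequence. Let $J$ be a continuous involution of a pair of spaces. Denote by $C_*$ the relative singular complex of the pair, by $C_*^J$ that of its fixed point sets, and put $\widehat C_*=(1+J)C_*$. As $J$ permutes the singular simplices, the sequence
\begin{align*}
	0\longrightarrow\widehat C_*\oplus C_*^J\longrightarrow C_*\xrightarrow{\ 1+J\ }\widehat C_*\longrightarrow0
\end{align*}
is exact. If $H_*(C_*)=0$, the connecting homomorphisms are therefore natural isomorphisms
\begin{align}\label{Eq:Smith}
	H_{q+1}(\widehat C_*)\cong H_q(\widehat C_*)\oplus H_q(C_*^J)\quad\text{for all }q\in\Z.
\end{align}
The groups $H_q(\widehat C_*)$ form an equivariant singular homology theory in the sense of Illman \cite{Illman}. They are invariant under equivariant homotopies and can be computed from an equivariant triangulation. In particular, for a pair of open invariant sets in a finite dimensional space $V$ with a linear involution, they vanish when $q>\dim V+1$.

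\begin{lemma}\label{Le:Smith}
	Let $0\leq i<j$. If $I$ is $i$-trivial, then it is $(i+1)$-trivial.
\end{lemma}

\begin{proof}
	We first note that for every $\delta>0$ there is a linear operator $K\colon W\to W$ of finite rank which commutes with $v\mapsto v\circ\tau$ and satisfies
	\begin{align}\label{Eq:FiniteRank}
		\|\nabla Kv\|_p\leq(1+\delta)\|\nabla v\|_p\qquad\text{and}\qquad\|Kv-v\|_p\leq\delta\|\nabla v\|_p.
	\end{align}
	Indeed, a slight dilation followed by a mollification is a bounded operator $L^p(B_1)\to W$ which satisfies \eqref{Eq:FiniteRank} on $W$ with $\delta/2$ in place of $\delta$. We apply it to the piecewise constant function formed by the averages of $v$ on a grid of cubes. This gives an operator of finite rank, which by Poincar\'e's inequality satisfies \eqref{Eq:FiniteRank} if the grid is fine enough. Averaging its conjugates by the powers of $\tau$ preserves \eqref{Eq:FiniteRank}.

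	The rotation by $2\pi/2^{i+1}$ acts on $W_i$ as an involution $J$ with fixed space $W_{i+1}$. Let $a<b$ be in $I$, let $\eps>0$ satisfy $a-\eps\in I$, and consider the inclusion
	\begin{align}\label{Eq:Inclusion}
		(E_i^{b-\eps},E_i^{a-\eps})\hookrightarrow(E_i^b,E_i^a).
	\end{align}
	If $R(v)<\Lambda$ and $\delta$ is small in terms of $\eps$, then \eqref{Eq:FiniteRank} implies that $(1-t)v+tKv\neq0$ and
	\begin{align*}
		R((1-t)v+tKv)\leq\left(\frac{1+\delta}{1-\delta\Lambda^{1/p}}\right)^pR(v)\leq R(v)+\eps\quad\text{for all }t\in[0,1].
	\end{align*}
	Hence \eqref{Eq:Inclusion} is equivariantly homotopic to a map which factors through a pair of open invariant sets in the finite dimensional space $K(W_i)$. So it induces the zero map on $H_q(\widehat C_*)$ for all large $q$. Both pairs in \eqref{Eq:Inclusion} have vanishing homology. By \eqref{Eq:Smith} and downward induction on $q$, the inclusion induces the zero map on $H_q(\widehat C_*)$ and on $H_q(C_*^J)$ for all $q$. In other words,
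	\begin{align*}
		H_*(E_{i+1}^{b-\eps},E_{i+1}^{a-\eps})\to H_*(E_{i+1}^b,E_{i+1}^a)
	\end{align*}
	is zero. Since cycles have compact supports, every class on the right comes from the left for some $\eps>0$, and the assertion follows.
\end{proof}

\begin{theorem}\label{Th:Stability}
	Let $N\geq3$ and $1<p<2$. For every $n\in\N$ there exists $\eps>0$ such that every domain $\Omega'$ with $B_{1-\eps}\subseteq\Omega'\subseteq B_1$ has at least $n$ distinct Dirichlet eigenvalues in $(0,\Lambda)$ which are not variational.
\end{theorem}

\begin{proof}
	For $a<\Lambda$, the involution $T$ acts freely on $E_j^a$ by \eqref{Eq:Lambda}. Let $\omega_a\in H^1(E_j^a/T)$ be the class of the double covering and let $\iota(a)$ be the least $q\geq0$ with $\omega_a^q=0$. The function $\iota$ is nondecreasing. Lemma \ref{Le:Detection} gives an equivariant map $E_j^a\to\R^\ell\setminus\{0\}$, so $\iota(a)\leq\ell<\infty$. If $a>c_q$, some member of $\Gamma_q$ maps $\partial P_q$ into $E_j^a$, so $\iota(a)\geq q$. Hence $\iota(a)\to\infty$ as $a\to\Lambda$, and there are infinitely many disjoint open intervals $I_1,I_2,\ldots\subseteq(0,\Lambda)$ on each of which $\iota$ is not constant.

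	None of them is $j$-trivial. Indeed, let $a<b<\Lambda$ and $H_*(E_j^b,E_j^a)=0$. For $J=T$ we have $C_*^J=0$, and $\widehat C_*$ is isomorphic to the singular complex of $(E_j^b/T,E_j^a/T)$. By \eqref{Eq:Smith} and upward induction from $q=-1$, this pair has vanishing homology. So the inclusion $E_j^a/T\to E_j^b/T$ is an isomorphism in cohomology, and $\iota(a)=\iota(b)$.

	By Lemma \ref{Le:Smith}, none of the intervals is $0$-trivial. By Lemma \ref{Le:Trivial}, each of them contains an eigenvalue of every admissible $\Omega'$ once $\eps$ is small enough. The variational eigenvalues do not decrease when the domain shrinks, so the number of those of $\Omega'$ below $\Lambda$ is bounded by some $n_0$ independent of $\Omega'$. It suffices to choose $\eps$ suitable for $I_1,\dots,I_{n+n_0}$.
\end{proof}

\end{document}
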